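# The unitary dual of boundary-transitive groups acting on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible unitary representations of every closed, noncompact, boundary-transitive group of automorphisms of a thick locally finite tree. The classification is in terms of the branching rules between an edge stabilizer and the adjacent vertex stabilizers. The unitary dual is a disjoint union of copies of the duals of the trivial group, of $\mathbb Z$ and of the infinite dihedral group. We also determine the category of smooth representations and the Plancherel measure. As a consequence, every Bernstein component of a reductive $p$-adic group of semisimple rank one has a Bushnell–Kutzko type, for every $p$. The main tool is the collapse of equivariant sheaves introduced by Johnson and Weissman.

## 1. Introduction

### The problem and previous work

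Let $T$ be a locally finite tree with all degrees at least 3. Let $G\le \operatorname{Aut}(T)$ be closed, noncompact and transitive on $\partial T$. The problem is to describe the unitary dual $\widehat G$.

The representations with a nonzero vector fixed by an edge fixator have been known since the 1970s [Ma, Ol, FN]. The others were classified by Ol'shanskii for $\operatorname{Aut}(T)$ [Ol], by Amann for groups with Tits' independence property [Am], and by Semal for Radu groups [Se]. The introduction of [Se] records that they are not classified in general.

The strongest general result is due to Houdayer and Morando [HM], who recently proved Nebbia's conjecture: $G$ is uniformly admissible, hence of type I. Their main theorems do not list the irreducible representations or describe the topology of $\widehat G$. We do both.

For $p$-adic groups, a related problem of Bushnell and Kutzko [BK1] asks whether every Bernstein component has a *type*. This is an irreducible representation of a compact open subgroup that occurs in exactly the irreducible representations of that component. Types are known for:

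- $GL_n$, $SL_n$ and $GL_m(D)$ [BK2, GR, SS];
- classical groups and their quaternionic forms when $p\neq2$ [MS, SY];
- tame groups when $p$ does not divide the order of the Weyl group [KY, Fi].

For arbitrary groups of rank one, Weissman [We] and Johnson–Weissman [JW] treat the supercuspidal representations.

### Setting

Throughout, $G$ is a second countable, totally disconnected, locally compact group. It acts without inversions on an infinite locally finite tree $X$, with compact open stabilizers, and we assume:

**(T)** Each vertex stabilizer is transitive on each sphere about that vertex.

The groups above satisfy (T) by [BM, Lemma 3.1.1], after subdividing $T$ if there are inversions. So do reductive groups of semisimple relative rank one with compact centre over a nonarchimedean local field, and their finite central extensions.

Fix an edge $e_0=\{x_0,x_1\}$. Let $K_i$ be the stabilizer of $x_i$, and put $I=K_0\cap K_1$. There are two orbits of vertices, which we call colours 0 and 1, and $G=K_0*_IK_1$. The group $G$ is unimodular. Fix a Haar measure $\mu$.

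Representations are complex. For a finite-dimensional smooth representation $\sigma$ of a compact open subgroup $J$, put
$$P(\sigma)=\operatorname{c-Ind}_J^G\sigma,\qquad d(\sigma)=\dim\sigma/\mu(J).$$
For $\lambda\in\widehat I$, put $\lambda^i=\operatorname{Ind}_I^{K_i}\lambda$.

Let $\Gamma$ be the graph with vertex set $\widehat K_0\sqcup\widehat K_1$ and with an edge $\lambda$ joining $\lambda^0$ to $\lambda^1$ whenever both are irreducible. Multiple edges are allowed. A component of $\Gamma$ is **terminal** if, whenever some $\lambda^i$ is one of its vertices, $\lambda^{1-i}$ is irreducible.

A **fork** consists of distinct $\lambda_1,\dots,\lambda_n\in\widehat I$, with $n\geq1$, and alternating colours $i_0,\dots,i_n$, such that:

- $\lambda_j^{i_j}\cong\lambda_{j+1}^{i_j}$ is irreducible for $1\le j<n$;
- $\lambda_1^{i_0}=\alpha\oplus\alpha'$ and $\lambda_n^{i_n}=\beta\oplus\beta'$, where $\alpha,\alpha',\beta,\beta'$ are irreducible and lie in four distinct terminal components.

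These four components are the *ends* of the fork.

### Results

**Theorem A.** The terminal components of $\Gamma$ are partitioned into sets $\mathfrak b$, called blocks, of the following three kinds.

| $\mathfrak b$ consists of | $W_{\mathfrak b}$ | $(J_{\mathfrak b},\sigma_{\mathfrak b})$ |
|---|---|---|
| one tree that is not an end of a fork | $1$ | $(K_i,\rho)$, for any vertex $\rho$ of it |
| one component with exactly one cycle | $\mathbb Z$ | $(K_i,\rho)$, for any vertex $\rho$ of it |
| the four ends of a fork | $D_\infty$ | $(I,\lambda_1)$ |

Moreover:

1. $\operatorname{End}_GP(\sigma_{\mathfrak b})\cong\mathbb C[W_{\mathfrak b}]$ as $*$-algebras.
2. The functor $V\mapsto(\operatorname{Hom}_{J_{\mathfrak b}}(\sigma_{\mathfrak b},V))_{\mathfrak b}$ is an equivalence from smooth representations of $G$ to $\prod_{\mathfrak b}\operatorname{Mod}\mathbb C[W_{\mathfrak b}]$.
3. The same functor gives a homeomorphism $\widehat G\cong\bigsqcup_{\mathfrak b}\widehat{W_{\mathfrak b}}$. The algebra $C^*(G)$ is a $c_0$-sum of ideals Morita equivalent to the algebras $C^*(W_{\mathfrak b})$.

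For a fork, induction in stages gives
$$P(\alpha)\oplus P(\alpha')\cong P(\lambda_1)\cong P(\beta)\oplus P(\beta').$$
Let $p,q$ be the orthogonal projections of $P(\lambda_1)$ onto $P(\alpha)$ and $P(\beta)$. The generators of $D_\infty$ are $2p-1$ and $2q-1$. Its dual consists of two-dimensional representations, indexed by $z=\operatorname{tr}(pq)\in(0,1)$, and four characters. We index the characters by $(\gamma,\delta)\in\{\alpha,\alpha'\}\times\{\beta,\beta'\}$, where $\gamma=\alpha$ means $p=1$ and $\delta=\beta$ means $q=1$.

**Theorem B.** The Plancherel measure on $\widehat{W_{\mathfrak b}}$ is as follows.

- If $W_{\mathfrak b}=1$, it is the mass $d(\rho)$.
- If $W_{\mathfrak b}=\mathbb Z$, it is $d(\rho)$ times the Haar probability measure.
- If $W_{\mathfrak b}=D_\infty$, put $D=d(\lambda_1)$. The character $(\gamma,\delta)$ has mass $\max(0,d(\gamma)+d(\delta)-D)$. On $(0,1)$ the measure is
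$$D\,\frac{\sqrt{(z_+-z)(z-z_-)}}{2\pi z(1-z)}\,1_{[z_-,z_+]}\,dz,\qquad z_\pm=\frac{\big(\sqrt{d(\alpha)d(\beta')}\pm\sqrt{d(\alpha')d(\beta)}\big)^2}{D^2}.$$

**Corollary C.** Let $\mathcal G$ be the group of points of a connected reductive group of semisimple relative rank one over any nonarchimedean local field. Every Bernstein component of $\mathcal G$ has a type.

The trivial representation of $I$ is a fork with $n=1$. Its block is the classical family of spherical and special representations.

The classification takes the representation theory of the compact groups $K_0,K_1,I$ as its input. We do not construct the types by arithmetic data, and we do not claim that they are covers in the sense of [BK1].

### Method

Johnson and Weissman [JW], building on [We], realize an irreducible cuspidal representation as the compactly supported sections of a sheaf on $X$. They then collapse the sheaf from the leaves of supports. We apply collapse to arbitrary maps between projective representations. This needs neither cuspidality nor their systems of filtration subgroups.

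The result, Theorem 3.1, is an analogue of Bergman's theorem on projective modules over coproducts of rings [Be]. The sheaves we use resemble Waldhausen's Mayer–Vietoris presentations [Wa]. Collapse also shows that isomorphic projectives are *unitarily* isomorphic. Together with the linear growth supplied by (T), this leaves only three kinds of block. We do not use [HM].

## 2. Standard modules

"Module" means smooth $G$-representation. Let $H=C_c^\infty(G)$, with its usual involution and its trace $\tau(x)=x(1)$. For a compact open subgroup $U$, let $\varepsilon_U=1_U/\mu(U)$.

For $\sigma\in\widehat J$, choose a projection $\varepsilon_\sigma\in C^\infty(J)$ that has rank one in $\sigma$ and vanishes in the other irreducible representations of $J$. Then $P(\sigma)\cong H\varepsilon_\sigma$ is finitely generated and projective. Maps $H\varepsilon\to H\varepsilon'$ are right multiplications by elements of $\varepsilon H\varepsilon'$, and adjoints correspond to the involution. If an endomorphism $f$ of $P(\sigma)$ compresses to the scalar $c$ on the base copy of $\sigma$, then
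$$\tau(f)=c\,d(\sigma).\tag{2.1}$$

A **datum** $M$ is a pair $(M_0,M_1)$ of finite-dimensional smooth representations of $K_0$ and $K_1$. Its **standard module** is
$$P(M)=P(M_0)\oplus P(M_1)=\bigoplus_xM_x,$$
with one fibre at each vertex $x$. We give it an invariant inner product for which the fibres are orthogonal. Put $d(M)=d(M_0)+d(M_1)$. Every $P(\sigma)$ is standard, since a compact subgroup fixes a vertex.

Write $|xy|$ for distance in $X$. A $G$-map $f:P(M)\to P(N)$ has a finite **radius**, the least $r$ such that $f(M_x)\subset\bigoplus_{|xy|\le r}N_y$ for all $x$. Hence it has an adjoint $f^*:P(N)\to P(M)$.

A **move** replaces a summand $\lambda^i$ of a datum by $\lambda^{1-i}$. Write $M\sim N$ if $M$ and $N$ are related by moves and isomorphisms. Moves preserve $d$.

We have $P(\lambda)=\bigoplus_e\lambda_e$, summed over the edges of $X$. At a vertex $x$ of colour $i$, the fibre of $P(\lambda^i)$ is $\bigoplus_{e\ni x}\lambda_e$. Regrouping the summands gives a unitary isomorphism $P(\lambda^0)\cong P(\lambda^1)$, called the **transfer** along $\lambda$.

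## 3. Collapse

**Theorem 3.1.**

(a) Every finitely generated projective module is isomorphic to a standard module.

(b) If $P(M)\cong P(N)$, then $M\sim N$. In particular, there is a unitary isomorphism $P(M)\to P(N)$.

A *sheaf* $\mathcal S$ consists of finite-dimensional smooth representations $\mathcal S_0,\mathcal S_1,\mathcal S_E$ of $K_0,K_1,I$, together with $I$-maps $\mathcal S_i\to\mathcal S_E$. Translating by $G$ gives stalks and restriction maps $\mathcal S_x\to\mathcal S_e$ on all of $X$. Let
$$\partial:\bigoplus_x\mathcal S_x\to\bigoplus_e\mathcal S_e$$
be restriction from the endpoint of colour 0 minus restriction from the endpoint of colour 1. Its kernel and cokernel are $H_c^0(\mathcal S)$ and $H^1_c(\mathcal S)$. A short exact sequence of sheaves gives a six-term exact sequence.

We call the following sheaves **bricks**.

- A *vertex brick* has $\mathcal S_i=\rho$ irreducible and the other two spaces zero. It has $H^0_c=P(\rho)$ and $H^1_c=0$.
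- An *elementary brick* $\mathcal E_i(\lambda)$ has $\mathcal S_i=\lambda^i$, $\mathcal S_E=\lambda\in\widehat I$ and $\mathcal S_{1-i}=0$. Its restriction maps are the projections $\bigoplus_{e'\ni x}\lambda_{e'}\to\lambda_e$. It has $H^0_c=H^1_c=0$.

The next lemma is the leaf argument of [We, JW], extended to $H^1_c$.

**Lemma 3.2.** If $H^0_c(\mathcal S)\ne0$, or if $\mathcal S\neq0$ and $H^1_c(\mathcal S)=0$, then $\mathcal S$ contains a brick.

*Proof.* In either case there is a nonzero $s\in\bigoplus_x\mathcal S_x$ such that $\partial s$ vanishes off $e_0$. Take $x$ in its support farthest from the midpoint of $e_0$. Then $s_x$ restricts to zero on all edges at $x$ except possibly one. After translating, we find a colour $i$ for which
$$L=\{v\in\mathcal S_{x_i}: v\text{ restricts to }0\text{ on every edge }e\neq e_0\}$$
is nonzero.

If a nonzero vector of $\mathcal S_{x_i}$ restricts to zero on all edges, the space of such vectors contains a vertex brick. Otherwise $L$ injects into $\mathcal S_E$. Choose an irreducible $I$-subspace $\lambda\subset L$. Its translates $\lambda_e$, for $e\ni x_i$, are independent, because restriction to $e$ is injective on $\lambda_e$ and kills the others. They generate a copy of $\mathcal E_i(\lambda)$. ∎

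For a brick $\mathcal B\subset\mathcal S$ we have $H_c^1(\mathcal S)\cong H^1_c(\mathcal S/\mathcal B)$ and an exact sequence
$$0\to H^0_c(\mathcal B)\to H^0_c(\mathcal S)\to H_c^0(\mathcal S/\mathcal B)\to0.$$
Standard modules are projective. Induction on $\dim\mathcal S_0+\dim\mathcal S_1+\dim\mathcal S_E$ therefore gives two facts:

- $H^0_c(\mathcal S)$ is always isomorphic to a standard module.
- If $H^1_c(\mathcal S)=0$, then $\mathcal S$ has a finite filtration whose successive quotients are bricks. If $[\mathcal S]$ is the datum formed by the vertex bricks in it, then $H^0_c(\mathcal S)\cong P([\mathcal S])$.

**Lemma 3.3.** Up to $\sim$, the datum $[\mathcal S]$ is independent of the filtration.

*Proof.* Induct on dimension. Let $\mathcal B,\mathcal B'$ be the first terms of two filtrations. We may assume $\mathcal B\ne\mathcal B'$. Put $\mathcal D=\mathcal B\cap\mathcal B'$ and $\mathcal C=\mathcal S/(\mathcal B+\mathcal B')$. Vanishing of $H_c^1$ passes to quotients. By induction, the two data are equivalent to
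$$[\mathcal B]\oplus[\mathcal B'/\mathcal D]\oplus[\mathcal C]\quad\text{and}\quad[\mathcal B']\oplus[\mathcal B/\mathcal D]\oplus[\mathcal C].$$
If $\mathcal D=0$, these agree.

Suppose $\mathcal D\ne0$. A vertex brick is simple, and every nonzero subsheaf of an elementary brick contains its edge stalk. So $\mathcal B\cong\mathcal E_i(\lambda)$ and $\mathcal B'\cong\mathcal E_{i'}(\lambda)$ share their edge stalk, and $\mathcal B/\mathcal D$ and $\mathcal B'/\mathcal D$ are supported on vertices. If $i=i'$, these quotients are isomorphic by semisimplicity. If $i\neq i'$, then $\mathcal D_0=\mathcal D_1=0$. The quotients are then $\lambda^0$ and $\lambda^1$, which differ by a move. ∎

*Proof of Theorem 3.1.* Let $f:P(M)\to P(N)$ have radius at most $r$. Define a sheaf $\mathcal T$ by
$$\mathcal T_x=\bigoplus_{|xw|\le r}M_w,\qquad\mathcal T_{\{x,y\}}=\bigoplus_{|xw|,|yw|\le r}M_w,$$
with projections as restriction maps. Forgetting $G$, it is the sum over $w$ of the constant sheaf $M_w$ on the ball of radius $r$ about $w$. Hence $H^0_c(\mathcal T)=P(M)$ and $H^1_c(\mathcal T)=0$.

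Regard $N$ as a sheaf with zero edge stalks. The maps $\mathcal T_x\to N_x$, $s\mapsto(fs)_x$, form a sheaf map that induces $f$ on $H^0_c$. Its kernel $\mathcal S$ has $H^0_c(\mathcal S)=\ker f$. Thus $\ker f$ is standard. A finitely generated projective is the kernel of an idempotent on a finite sum of modules $H\varepsilon_U$. This proves (a).

If $f$ is an isomorphism, then $\mathcal T\to N$ is onto: for $v\in N_x$, truncate $f^{-1}v$ to the ball of radius $r$ about $x$. The six-term sequence gives $H^0_c(\mathcal S)=H_c^1(\mathcal S)=0$. So $\mathcal S$ is filtered by elementary bricks, and $[\mathcal T]\sim N$. The same argument for the identity of $P(M)$, with the same $r$, gives $[\mathcal T]\sim M$. This proves (b). ∎

From now on, an **indecomposable** means an indecomposable finitely generated projective module. We always give it an inner product through an isomorphism with a standard module, even when it is a submodule of another one.

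**Corollary 3.4.** The map $\rho\mapsto P(\rho)$ induces a bijection from terminal components to isomorphism classes of indecomposables. Each $P(M)$ is unitarily a direct sum of at most $d(M)\max_i\mu(K_i)$ indecomposables.

*Proof.* By Theorem 3.1, $P(M)$ is indecomposable exactly when every datum equivalent to $M$ is irreducible. This says that the class of $M$ is a terminal component. Every irreducible datum has $d\ge1/\max_i\mu(K_i)$. For the second assertion, choose a datum equivalent to $M$ with the largest number of irreducible summands. ∎

## 4. Endomorphism rings

**Lemma 4.1.** Submodules of projective modules are projective. A nonzero map from an indecomposable to a projective module is injective.

*Proof.* Tensor a module $V$ with the exact sequence
$$0\to\mathbb C[G/I]\to\mathbb C[G/K_0]\oplus\mathbb C[G/K_1]\to\mathbb C\to0.$$
This resolves $V$ by modules compactly induced from compact open subgroups, which are projective. So every module has projective dimension at most one, which gives the first assertion. A map into a projective module then has projective image, so its kernel is a direct summand. ∎

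Call indecomposables $P,P'$ **linked** if $\operatorname{Hom}(P,P')\ne0$. This relation is symmetric by taking adjoints, and transitive by Lemma 4.1. We define the **blocks** to be its equivalence classes.

Fix a vertex $\rho$ of a terminal component $\Delta$. Put $P=P(\rho)$ and $R=\operatorname{End}_GP$. By Lemma 4.1, $R$ is a domain.

**Lemma 4.2.** Composing transfers gives an isomorphism $\pi_1(\Delta,\rho)\cong R^\times/\mathbb C^\times$. The transfer along a nontrivial reduced loop has trace zero.

*Proof.* The transfer along $\lambda$ carries $\lambda_e$ from one endpoint of $e$ to the other. Let $\lambda\neq\lambda'$ be edges of $\Delta$ with a common vertex. In a fibre of the corresponding module, $\lambda_e$ and $\lambda'_e$ are inequivalent irreducible representations of the stabilizer of $e$. They are therefore orthogonal, so $\lambda_e\subset\bigoplus_{e'\ne e}\lambda'_{e'}$.

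It follows that transfer along a reduced path of length $n$ sends each fibre into fibres at distance exactly $n$. This proves injectivity, and with (2.1) the assertion about traces.

For surjectivity, we show that every isomorphism $g:P(\rho')\to P(\rho)$, with $\rho'\in\Delta$, is a scalar multiple of a transfer along a path. Write $N_y$ and $M_x$ for the fibres of its source and target. Induct on the radius $m$ of $g$. For $m=0$, use Schur's lemma.

Let $m>0$. Then $g^{-1}$ also has positive radius $n$. The leading part
$$g^{\rm top}:N_y\to\bigoplus_{|yx'|=m}M_{x'}$$
is nonzero and equivariant for the stabilizer of $y$, hence injective. For $e\ni y$, let $L_e$ consist of the vectors whose leading part is supported in the branch at $y$ through $e$. These subspaces are independent.

Choose $v\in M_x$ such that $g^{-1}v$ has a component $w\neq0$ at a vertex $y$ with $|xy|=n$. Let $e$ be the edge at $y$ pointing towards $x$. If $|yx'|=m$ and $x'$ is not in the branch through $e$, then $|xx'|=n+m$. Only $w$ contributes to the $x'$-component of $gg^{-1}v=v$, and this component is zero. Hence $w\in L_e$.

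By irreducibility, $N_y=\bigoplus_{e\ni y}L_e$. So $\rho'$ is induced from some $\lambda\in\widehat I$ with $\lambda_e=L_e$. Since $\Delta$ is terminal, $\lambda$ is an edge of $\Delta$.

Let $e=\{y,y'\}$. The support of $g(L_e)$ lies within distance $m$ of $y$ in the branch through $e$. By parity, it lies within distance $m-2$ of $y$ elsewhere. So it lies within distance $m-1$ of $y'$. Precomposing $g$ with the transfer along $\lambda$ therefore lowers its radius. ∎

**Lemma 4.3.**

(a) $R$ is commutative. Either $R=\mathbb C$, or its fraction field is the function field of a complex curve.

(b) Every nonzero submodule $N\subset P$ is an indecomposable and contains $rP$ for some $0\ne r\in R$.

(c) $R$ is $\mathbb C$ or a Dedekind domain with countable class group.

(d) $R$ preserves every nonzero submodule $N\subset P$, and $\operatorname{End}N=R$. Every map $N\to P$ is $R$-linear.

*Proof.* (a) Let $R_n$ be the space of endomorphisms of radius at most $n$. Then $R_nR_m\subset R_{n+m}$. By (T), an endomorphism is determined by one matrix block for each distance. Hence
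$$\dim R_n\le(n+1)(\dim\rho)^2.$$
Every finitely generated subalgebra of $R$ is thus a domain of Gelfand–Kirillov dimension at most one.

Small and Warfield [SW] proved that a finitely generated prime algebra of Gelfand–Kirillov dimension one is a finite module over its centre. By Tsen's theorem, a finite-dimensional division algebra over a field of transcendence degree one over $\mathbb C$ is commutative. So these subalgebras are commutative, and hence so is $R$.

Suppose $z\in R_\ell\setminus\mathbb C$. If $k$ elements of $R_m$ are independent over $\mathbb C[z]$, then $\dim R_{m+n\ell}\ge k(n+1)$ for all $n$. So $k\le\ell(\dim\rho)^2$, and $\operatorname{Frac}R$ is finite over $\mathbb C(z)$.

(b) Some indecomposable $P'$ has a nonzero map to $N$. It is linked to $P$, so $P$ embeds in $P'$. Thus $N\supset rP$ with $r\neq0$. Since $rP\cap r'P\supset rr'P$, any two nonzero submodules of $P$ intersect nontrivially. In particular, $N$ has no nontrivial direct summand.

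The projective module $N$ is a summand of a direct sum $\bigoplus_jP_j$ of indecomposables. All but finitely many coordinate maps $N\to P_j$ kill the finitely generated module $rP$. Their kernels are nonzero summands of $N$, so these maps vanish. Hence $N$ is a summand of a finite subsum, and is finitely generated.

(c) For an ideal $\mathfrak a$, we have $\operatorname{Hom}(P,\mathfrak aP)=\mathfrak a$, because $P$ is finitely generated and projective. By (b), $\mathfrak aP$ is a quotient, and hence a summand, of some $P^n$. So $\mathfrak a$ is a summand of $R^n$, and $R$ is Dedekind unless $R=\mathbb C$.

The isomorphism class of $\mathfrak aP$ determines that of $\mathfrak a$. There are only countably many data up to isomorphism, so the class group is countable.

(d) The set $\mathfrak a=\operatorname{Hom}(P,N)$ is a nonzero ideal of $R$. An element $\varphi\in\operatorname{End}N$ acts $R$-linearly on $\mathfrak a$, hence as some $r\in R$. The map $\varphi-r:N\to P$ kills $\mathfrak aP$, so it vanishes by Lemma 4.1. Thus $\mathfrak a\subset\operatorname{End}N\subset R$.

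These inclusions show that $R$ lies in the fraction field of $\operatorname{End}N$ and preserves its nonzero ideal $\mathfrak a$. By (c) applied to $N$, the ring $\operatorname{End}N$ is Noetherian and integrally closed. So it equals $R$.

Finally, for $\psi:N\to P$ and $r\in R$, the map $\psi r-r\psi$ kills $\mathfrak aP$ by commutativity of $R$. So it vanishes. ∎

Every indecomposable in the block embeds in $P$. By (d), all of them have endomorphism ring $R$, which commutes with all maps between them. Taking adjoints in $rf=fr$, with $f\neq0$, shows that they all induce the same involution on $R$.

**Proposition 4.4.** Exactly one of the following holds.

- $R=\mathbb C$, and $\Delta$ is a tree.
- $R=\mathbb C[z]$ with $z^*=z$, and $\Delta$ is a tree.
- $R=\mathbb C[t,t^{-1}]$, the graph $\Delta$ has exactly one cycle, and $t$ is the unitary transfer along a generator of $\pi_1(\Delta,\rho)$.

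*Proof.* The group $R^\times/\mathbb C^\times\cong\pi_1(\Delta,\rho)$ is both a free group and abelian. So it is trivial or $\mathbb Z$.

Suppose $R\ne\mathbb C$. Let $Y$ be the smooth projective curve with function field $\operatorname{Frac}R$, and let $\Sigma\subset Y$ be the set of poles of elements of $R$. It is nonempty, and it is countable because $R$ has countable dimension.

Since $R$ is Dedekind, it is the ring of rational functions with poles only in $\Sigma$. Its class group is $\operatorname{Pic}(Y)/\langle\Sigma\rangle$. Hence $\operatorname{Pic}(Y)$ is countable, which forces $Y=\mathbb P^1$. If $|\Sigma|\ge3$, then $R^\times/\mathbb C^\times$ contains $\mathbb Z^2$, which is impossible.

So $R$ is a polynomial or Laurent polynomial ring, and Lemma 4.2 gives the assertions about $\Delta$ and $t$. If $R=\mathbb C[z]$, then $z^*$ has degree one. One of $z+z^*$ and $i(z-z^*)$ is then a self-adjoint generator. ∎

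## 5. The structure of a block

If $R=\mathbb C$, then $P$ is irreducible by Lemma 4.3(b), and it is the only indecomposable in its block.

Assume now that $R\neq\mathbb C$. For a point $a$ of $\mathbb C$ or $\mathbb C^\times$, write $\varpi_a=z-a$ or $\varpi_a=t-a$, respectively.

**Lemma 5.1.** There is a unique maximal submodule $P_a\subset P$ containing $\varpi_aP$, and $P/\varpi_aP$ has length 1 or 2. Let $\iota_a:P_a\to P$ be the inclusion and put $h_a=\iota_a\iota_a^*\in R$. If the length is 2, then
$$h_aR=\varpi_aR,\qquad\operatorname{Hom}(P,P_a)=\iota_a^*R.$$

*Proof.* Since $\varpi_a$ is injective and not invertible, $\varpi_aP$ lies in a maximal submodule $P_a$.

By Lemmas 4.1 and 4.3(b), a nonzero map between indecomposables has simple cokernel exactly when it is neither invertible nor a composite of two noninvertible maps between indecomposables. This condition is preserved by adjoints. Hence $\iota_a^*$ has simple cokernel, and $P/h_aP$ has length 2.

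Both $h_aP$ and $\varpi_aP$ lie in $P_a$, so $h_a$ and $\varpi_a$ are not coprime. Thus $\varpi_a$ divides $h_a$. It follows that $P/\varpi_aP$ has length at most 2, with equality only if $h_a/\varpi_a$ is a unit. In that case $\iota_a\operatorname{Hom}(P,P_a)$ is a proper ideal containing $h_a$, so it equals $h_aR$.

Finally,
$$\operatorname{Hom}(P,P/\varpi_aP)=R/\varpi_aR=\mathbb C.\tag{5.1}$$
So $P/\varpi_aP$ is not a direct sum of two simple modules, and $P_a$ is unique. ∎

Let $\Omega$ be the set of points where the length is 2. For finite $S\subset\Omega$, put $P_S=\bigcap_{a\in S}P_a$, with $P_\varnothing=P$. For $a\in\Omega$, put
$$V_a=P/P_a,\qquad V_a'=P_a/\varpi_aP.$$
These simple modules are not isomorphic, by (5.1) and the exactness of $\operatorname{Hom}(P,-)$.

**Lemma 5.2.** Every indecomposable in the block is isomorphic to exactly one $P_S$. For $a\in\Omega$, the dimension of $\operatorname{Hom}(P_S,V_a')$ is 1 if $a\in S$ and 0 otherwise.

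*Proof.* Lemma 5.1 applies to every nonzero submodule of $P$. So each nonzero submodule of $P/\varpi_a^kP$ has a unique maximal submodule, and the submodules form a chain. This chain consists of the images of the $\varpi_a^jP$ and, if $a\in\Omega$, of the $\varpi_a^jP_a$.

Every nonzero submodule of $P$ contains some $rP\neq0$. By the Chinese remainder theorem, it therefore has the form $r'P_S$, which is isomorphic to $P_S$.

The same description shows that the unique simple quotient of $P_S$ killed by $\varpi_a$ is $V_a'$ if $a\in S$, and $V_a$ if $a\in\Omega\setminus S$. This proves the last assertion, and shows that $S$ is determined by the isomorphism class. ∎

**Proposition 5.3.** If $R=\mathbb C[t,t^{-1}]$, then $\Omega$ is empty. If $R=\mathbb C[z]$, then $\Omega$ has exactly two points $a,b$, and we can normalize so that $h_a=z$ and $h_b=1-z$.

*Proof.* In the Laurent case, a point $a\in\Omega$ would give a self-adjoint element $h_a=ct^k(t-a)$. Since $t^*=t^{-1}$, its set of exponents $\{k,k+1\}$ would be symmetric about 0. This is impossible.

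Let $R=\mathbb C[z]$. For $a\in\Omega$, the element $h_a$ is a real polynomial of degree one, so $a$ is real.

*There are at most two points.* Let $a\ne b$ lie in $\Omega$, and write $P_{ab}=P_a\cap P_b$. The exact sequence $0\to P_{ab}\to P_a\oplus P_b\to P\to0$ splits, so
$$P\oplus P_{ab}\cong P_a\oplus P_b.\tag{5.2}$$
By Theorem 3.1(b), there is an isometric $G$-map $P\to P_a\oplus P_b$. Its components are $\iota_a^*r$ and $\iota_b^*s$ for some $r,s\in R$. Hence
$$1=r^*r\,h_a+s^*s\,h_b.\tag{5.3}$$
So there is no real point at which $h_a$ and $h_b$ are both $\le0$. In particular, their leading coefficients have opposite signs. This holds for every pair of points, so $|\Omega|\le2$.

*There are at least two points.* Suppose $|\Omega|\le1$. Let $f$ be a map from $P$ to a standard module. By Corollary 3.4 and Lemmas 5.1 and 5.2, $f^*f$ is a sum of terms $r^*r$ and, if $\Omega=\{a\}$, terms $s^*s\,h_a$. So all the polynomials $f^*f$ are nonnegative on one fixed real half-line.

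Write $P=H\varepsilon$. The algebra $\varepsilon H\varepsilon$ is spanned by the elements $\varepsilon g\varepsilon$, with $g\in G$. So each self-adjoint element is a positive linear combination of elements
$$\omega\,\varepsilon g\varepsilon+\bar\omega\,\varepsilon g^{-1}\varepsilon=xx^*-2\varepsilon,\qquad x=\varepsilon+\omega\,\varepsilon g,\quad|\omega|=1.$$
For small $U$, right multiplication by $x$ is a map $f:P\to H\varepsilon_U$, and $f^*f$ is right multiplication by $xx^*$. Thus, for large $c$, both $c+z$ and $c-z$ are sums of elements $f^*f$. They cannot both be nonnegative on a half-line, a contradiction.

*Normalization.* Make a real affine change of variable so that $a=0$ and $b=1$. By (5.3), $h_a(1)>0$ and $h_b(0)>0$. Now rescale the inner products on $P_a$ and $P_b$. ∎

A block with $R=\mathbb C[t,t^{-1}]$ thus contains one indecomposable. A block with $R=\mathbb C[z]$ contains four: $P,P_a,P_b,P_{ab}$. We call the latter blocks **dihedral**.

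## 6. Dihedral blocks and forks

**Proposition 6.1.** The dihedral blocks are exactly the sets of ends of forks. For a fork, the two pairs $\{P(\alpha),P(\alpha')\}$ and $\{P(\beta),P(\beta')\}$ are $\{P,P_{ab}\}$ and $\{P_a,P_b\}$, in some order.

*Proof.* In a dihedral block, Lemma 5.2 shows that $P_S\oplus P_{S'}$ determines how many of $S,S'$ contain $a$, and how many contain $b$. So (5.2) is the only isomorphism between sums of two different unordered pairs of indecomposables.

A fork gives $P(\alpha)\oplus P(\alpha')\cong P(\beta)\oplus P(\beta')$, with four nonisomorphic indecomposables. They lie in one block, since otherwise comparing the parts in each block would give $P(\alpha)\cong P(\beta)$ or $P(\alpha)\cong P(\beta')$. That block is therefore dihedral, and the pairs are as stated.

Conversely, take a dihedral block and put $Q=P\oplus P_{ab}$. Define the rank of a summand $Q'$ of $Q$ to be the $R$-rank of $\operatorname{Hom}(P,Q')$. Each indecomposable summand has rank one, and $Q$ has rank two. So a datum for $Q$ is either irreducible or has two irreducible summands, both in terminal components.

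By (5.2) and Theorem 3.1(b), some sequence of moves joins two data of the second kind with different pairs of components. Choose a shortest such sequence. Its intermediate data are irreducible, and no datum is repeated.

A move using a $\lambda$ with $P(\lambda)$ of rank one joins two data of the second kind with the same pair of components. So no such move occurs. Every move therefore replaces the whole datum $\lambda_j^{i_{j-1}}$ by $\lambda_j^{i_j}$. The $\lambda_j$ are distinct because no datum is repeated. They form a fork. ∎

Fix a fork and put $Q=P(\lambda_1)$, with the projections $p,q$ of the introduction. Since Section 5 applies to any indecomposable of the block, we may take $P=P(\alpha)$. We label $a,b$ so that $P(\beta)\cong P_a$. Then $p\operatorname{End}(Q)p=R=\mathbb C[z]$.

**Lemma 6.2.** $pqp=z$.

*Proof.* Write $pqp=\phi(z)$. As in (5.3), we have $\phi=r^*r\,z$ and $1-\phi=s^*s\,(1-z)$. So $\phi(0)=0$ and $\phi(1)=1$. It suffices to prove that $\phi$ has degree one. We do this by deforming a representation of the amalgam.

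Choose $z_0$ with $\phi(z_0)\notin\{0,1\}$. Put $V=P/(z-z_0)P$ and
$$L=\operatorname{Hom}_G(Q,V)=\operatorname{Hom}_I(\lambda_1,V).$$
Each $\operatorname{Hom}(P,P_S)$ is a nonzero ideal of $R$. Taking adjoints, $\operatorname{Hom}(P_S,P)$ is free of rank one, so $\operatorname{Hom}(P_S,V)$ is a line. Thus $\dim L=2$, and $p,q$ act on $L$ as idempotents of rank one with $\operatorname{tr}(pq)=\phi(z_0)$.

Choose $\nu\in\operatorname{End}_{\mathbb C}L$ with kernel and image both equal to $\operatorname{im}p$. Since $\operatorname{tr}(pq)\ne0,1$, this line is neither $\ker q$ nor $\operatorname{im}q$. Therefore $\operatorname{tr}(\nu q)\ne0$.

For $c\in\mathbb C$, let $u_c$ be the $I$-automorphism of $V$ that acts by $1+c\nu$ on the multiplicity space $L$ and trivially on the other isotypic components. Conjugate the action of $K_{i_0}$ by $u_c$, and leave the action of $K_{i_1}$ unchanged. The two actions agree on $I$. They define a smooth representation $V^{(c)}$ of $G=K_0*_IK_1$, with the same multiplicity space $L$.

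On $L$, the operator $p$ is defined by the action of $K_{i_0}$. It becomes
$$(1+c\nu)\,p\,(1-c\nu)=p-c\nu.$$
The operator $q$ is computed by passing from the multiplicity space of $\lambda_j$ to that of $\lambda_{j+1}$ using $K_{i_j}$, applying a projection defined by $K_{i_n}$, and returning. Here the group $K_{i_0}$ is used only on multiplicity spaces of $\lambda_j$ with $j\geq2$, where $u_c$ is trivial. So $q$ is unchanged.

Let $\zeta(c)$ be the trace of $z\in p\operatorname{End}(Q)p$ on $L$, for the representation $V^{(c)}$. It is a polynomial in $c$. Indeed, $u_c^{\pm1}$ are linear in $c$, each element of $G$ is a finite word in $K_0\cup K_1$, and the action of $z$ involves finitely many elements of $G$. Since $p$ has rank one,
$$\phi(\zeta(c))=\operatorname{tr}\big((p-c\nu)q\big)=\phi(z_0)-c\operatorname{tr}(\nu q).$$
The right side has degree one, so $\phi$ has degree one. ∎

**Proposition 6.3.** The projections $p,q$ give a $*$-isomorphism $\mathbb C[D_\infty]\cong\operatorname{End}Q$. They are freely independent for the normalized trace $\tau/D$, where $D=d(\lambda_1)$.

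*Proof.* Put $f=(1-p)qp\in\operatorname{Hom}(P,P_{ab})$. Then $f^*f=z(1-z)$. Write $f=f_0r$, with $f_0$ a generator of this free $R$-module of rank one. Then $r^*r$ divides $z(1-z)$, which has simple real roots. So $r$ is constant, and $f$ is a generator.

The identity $(1-p)(1-q)(1-p)f=f\,pqp$ shows that $(1-p)(1-q)(1-p)$ acts as $z$ on $P_{ab}$. The four corners of $\operatorname{End}Q$ with respect to $p$ therefore have the bases
$$p(qp)^k,\qquad f(qp)^k,\qquad(pq)^kf^*,\qquad(1-p)\big((1-q)(1-p)\big)^k\qquad(k\ge0).$$
The same words span the universal algebra $\mathbb C[D_\infty]$ on two projections. This proves the isomorphism.

For freeness, recall that $P(\lambda_j)$ has one fibre on each edge of $X$. Call a map between such modules a *turn of colour $i$* if it sends the fibre on each edge $e$ into the fibres on the other edges through the endpoint of $e$ of colour $i$.

The isomorphism $P(\lambda_j)\cong P(\lambda_{j+1})$ and its inverse are turns of colour $i_j$, since $\lambda_j\not\cong\lambda_{j+1}$. By (2.1), $p-d(\alpha)/D$ is a turn of colour $i_0$. Likewise $q-d(\beta)/D$ is a product of turns of colours $i_1,\dots,i_n,\dots,i_1$.

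An alternating word in these two centred elements is thus a product of turns of alternating colours. It moves fibres along paths without backtracking. Its diagonal blocks vanish, and so does its trace. This is freeness. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Corollary 3.4 and Propositions 4.4, 5.3 and 6.1 give the description of the blocks. Propositions 4.4 and 6.3 give (1).

Write $\varepsilon_{\mathfrak b}=\varepsilon_{\sigma_{\mathfrak b}}$. Each $\mathbb C[W_{\mathfrak b}]$ has an anti-automorphism fixing our generators, so we may identify it with $\varepsilon_{\mathfrak b}H\varepsilon_{\mathfrak b}$.

Every indecomposable in $\mathfrak b$ is unitarily isomorphic to an orthogonal summand of $H\varepsilon_{\mathfrak b}$. So the modules $H\varepsilon_{\mathfrak b}$ form a generating family of finitely generated projectives, with no nonzero maps between distinct members. Morita theory gives (2).

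For (3), Corollary 3.4 gives, for each compact open subgroup $U$, a finite sum
$$\varepsilon_U=\sum_jv_jv_j^*,\qquad v_j\in\varepsilon_UH\varepsilon_{\mathfrak b(j)}.\tag{7.1}$$
Let $(\theta,\mathcal K)$ be a unitary representation of $W_{\mathfrak b}$. On $H\varepsilon_{\mathfrak b}\otimes\mathcal K$, define
$$\langle x\otimes\xi,\,y\otimes\eta\rangle=\langle\theta(y^*x)\xi,\eta\rangle.$$
This form is $G$-invariant. It is positive semidefinite: if $U$ fixes all the $x_k$, then (7.1) gives
$$\Big\langle\sum_kx_k\otimes\xi_k,\sum_kx_k\otimes\xi_k\Big\rangle=\sum_{j:\,\mathfrak b(j)=\mathfrak b}\Big\|\sum_k\theta(v_j^*x_k)\xi_k\Big\|^2.$$
The separated completion is a unitary representation of $G$ whose $\varepsilon_{\mathfrak b}$-corner is $\theta$. Hence $\varepsilon_{\mathfrak b}C^*(G)\varepsilon_{\mathfrak b}=C^*(W_{\mathfrak b})$.

The closed ideals generated by the $\varepsilon_{\mathfrak b}$ are mutually orthogonal, and their sum is dense by (7.1). Each is Morita equivalent to its full corner $C^*(W_{\mathfrak b})$. Compression to a full corner induces a homeomorphism of spectra. This proves (3). ∎

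**Proof of Theorem B.** By Theorem A, $G$ is of type I. Apply the Plancherel formula to $\varepsilon_{\mathfrak b}H\varepsilon_{\mathfrak b}$. It shows that the Plancherel measure on $\widehat{W_{\mathfrak b}}$ is the unique measure decomposing the trace $\tau$ on $\mathbb C[W_{\mathfrak b}]$ into irreducible characters.

For $W_{\mathfrak b}=1$, we have $\tau(1)=d(\rho)$. For $W_{\mathfrak b}=\mathbb Z$, we also have $\tau(t^n)=0$ for $n\ne0$, by Lemma 4.2.

For $D_\infty$, we use the law of two free projections [VDN, §3.6]. If their normalized traces are $u$ and $v$, then $p\wedge q$ has normalized trace $\max(0,u+v-1)$. On $(0,1)$, the law of $pqp$ is
$$\frac{\sqrt{(z_+-z)(z-z_-)}}{2\pi z(1-z)}\,1_{[z_-,z_+]}\,dz,\qquad z_\pm=\big(\sqrt{u(1-v)}\pm\sqrt{v(1-u)}\big)^2.$$
By Proposition 6.3, this applies with $u=d(\alpha)/D$ and $v=d(\beta)/D$. Replacing $p$ or $q$ by its complement gives the other three atoms. Multiplying by $D$ completes the proof. ∎

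**Proof of Corollary C.** Let $G\subset\mathcal G$ be the intersection of the kernels of the unramified characters. It is open and normal, and $\mathcal G/G$ is free abelian. It acts properly and strongly transitively on the Bruhat–Tits tree, so Theorem A applies to $G$, after subdivision if necessary. We use two standard facts [Bn]: each Bernstein component is an indecomposable category, and it is stable under unramified twists.

Let $\mathfrak s$ be a Bernstein component of $\mathcal G$. Choose an irreducible representation in $\mathfrak s$. By Theorem A(2), its restriction to $G$ contains some $\sigma_{\mathfrak b}$. Write $\varepsilon=\varepsilon_{\mathfrak b}$, and let $H(\mathcal G)$ be the Hecke algebra of $\mathcal G$.

The projection of $H(\mathcal G)\varepsilon$ onto its $\mathfrak s$-part is a nonzero central idempotent of $\varepsilon H(\mathcal G)\varepsilon$. It is fixed under multiplication by every character of $\mathcal G/G$, so it is supported on $G$. It therefore lies in $\mathbb C[W_{\mathfrak b}]$, whose only nonzero central idempotent is 1. Hence every irreducible representation containing $\sigma_{\mathfrak b}$ lies in $\mathfrak s$.

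Conversely, Theorem A(2) decomposes the category of smooth $\mathcal G$-representations into direct factors indexed by the $\mathcal G$-conjugacy classes of blocks of $G$. Since $\mathfrak s$ is indecomposable, it lies in the factor of $\mathfrak b$. Every nonzero representation in that factor has a nonzero part in some conjugate of $\mathfrak b$, hence in $\mathfrak b$ itself. So it contains $\sigma_{\mathfrak b}$. Thus $(J_{\mathfrak b},\sigma_{\mathfrak b})$ is a type for $\mathfrak s$. ∎
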